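\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{defi}{Definition}[section]
\newtheorem{Theorem}[defi]{Theorem}
\newtheorem{Proposition}[defi]{Proposition}
\newtheorem{Lemma}[defi]{Lemma}
\newtheorem{Remark}[defi]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\bS{\mathbb S}
\def\e{\varepsilon}\def\d{\partial}\def\vr{\varrho}\def\g{\gamma}
\def\ka{\kappa}\def\ze{\zeta}\def\ls{\lesssim}
\def\vu{\mathbf u}\def\vv{\mathbf v}\def\vn{\mathbf n}\def\ve{\mathbf e}
\def\vf{\mathbf f}\def\vF{\mathbf F}\def\bK{\mathbf K}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cT{\mathcal T}\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\zz{\mathfrak z}\def\fe{\mathfrak e}
\DeclareMathOperator{\Div}{div}
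\newcommand{\av}[1]{\langle #1\rangle}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\begin{document}
\title{Brinkman's law for the compressible Navier--Stokes equations in three
dimensional domains with holes of critical size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the instationary isentropic Navier--Stokes equations, at fixed Mach
number, in a bounded three dimensional domain perforated by no-slip balls of
radius $\e^3$ and mutual distance $\e$. The adiabatic exponent is $\g>3$, and
the ratio of the bulk viscosity $\eta$ to the shear viscosity $\mu$ is fixed
and sufficiently large. We show that the holes produce a friction force which,
outside the vacuum, equals $12\pi\mu\frac{3\eta+4\mu}{6\eta+11\mu}\vu$. This is
Brinkman's law, with a coefficient different from Stokes' $6\pi\mu$. The main
ingredient is a Liouville theorem which says that no gas stays trapped in front
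of a ball.
\end{abstract}

\section{Introduction}

A fluid moving through a cloud of small fixed obstacles loses momentum to them.
Homogenization asks for the effective law of this loss when the obstacles are
many and small. In three dimensions, holes of size $\e^\alpha$ at mutual
distance $\e$ exert a total force of order one exactly when $\alpha=3$. For
incompressible fluids this critical case leads to Brinkman's law. In this paper
we derive the corresponding law for a fluid that remains compressible in the
limit.

Let $\Omega\subset\R^3$ be a bounded smooth domain. Let $C_k$ be those closed
cubes $x_k+[-\frac\e2,\frac\e2]^3$, $x_k\in\e\mathbb Z^3$, that lie in
$\Omega$, and put
\[
a:=\e^3,\qquad \Omega_\e:=\Omega\setminus\bigcup_k\overline{B(x_k,a)}.
\]
In $(0,T)\times\Omega_\e$ we consider
\begin{gather}
\d_t\vr+\Div(\vr\vu)=0,\qquad
\d_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla\vr^\g=\Div\bS(\nabla\vu)+\vr\vf,
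\label{NS}\\
\bS(\nabla\vu)=\mu\big(\nabla\vu+\nabla^t\vu-\tfrac23\Div\vu\,\mathbb I\big)
+\eta\Div\vu\,\mathbb I,\qquad\mu>0,\ \eta\ge0,\notag
\end{gather}
with $\vu=0$ on $\d\Omega_\e$ and $\vf\in L^\infty((0,T)\times\Omega)$. The
viscosities do not depend on $\e$. We set
\be\label{const}
\beta=\eta+\frac\mu3,\qquad\nu=\mu+\beta,\qquad\ka=\frac{\mu}{2\mu+\beta},
\qquad\cK=12\pi\mu\,\frac{3\eta+4\mu}{6\eta+11\mu}.
\ee
Thus $\Div\bS(\nabla\vu)=\mu\Delta\vu+\beta\nabla\Div\vu$ is the Lam\'e
operator. Functions on $\Omega_\e$ are extended by zero. We write
$B_j=B(0,j)$, $\vn=(0,0,1)$, and $X\ls Y$ for $X\le CY$. If $X\ls Y\ls X$, we
write $X\simeq Y$.

\subsection{Known results}

For stationary incompressible flows, Tartar \cite{T} and Allaire \cite{A}
obtained Darcy's law for $1\le\alpha<3$, Brinkman's law for $\alpha=3$, and
unchanged equations for $\alpha>3$. For our balls the Brinkman term is
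$6\pi\mu\vu$. The instationary critical case is treated in \cite{FNN}.

For compressible flows, Masmoudi \cite{M} treated $\alpha=1$. Subcritical holes
were shown to disappear from the stationary equations in \cite{FL,DFL}. For
\eqref{NS} this was first proved by Lu and Schwarzacher \cite{LS}, when $\g>6$
and $\frac{\g-6}{2\g-3}\alpha>3$. Oschmann and Pokorn\'y \cite{OP} reached
$\g>3$ and $\alpha>\max\{3,\frac{2\g-3}{\g-3}\}$. See \cite{CO} for hard sphere
pressures.

In the critical case, Brinkman's law was derived from \eqref{NS} in
\cite{BO,BLMO} by letting the Mach number tend to zero fast enough, so that the
limit fluid is incompressible. To our knowledge, the critical limit in three
dimensions has not been identified at fixed Mach number for any choice of $\g$,
$\mu$, $\eta$.

\subsection{Difficulties}

\subsubsection{The pressure near a hole}

We begin with a heuristic description. Near a hole the viscous stress has size
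$1/a$. A pressure of order one cannot compete with it, so one expects the local
flow to solve the Lam\'e system instead of the Stokes system. The number $\cK$
is the drag coefficient of the unit ball for the Lam\'e system.

However, the Lam\'e flow compresses the fluid on the front of the ball and
deposits mass there. In a time that vanishes with $\e$, enough mass arrives to
fill a region as large as the hole with pressure of size $1/a$. Such cushions
of gas would have negligible total mass and energy, but they would change the
drag by an amount of order one. Estimates of Bogovski\u{\i} type, on which
\cite{LS,OP} rely, do not exclude them.

\subsubsection{New difficulties and a technical theorem}

We blow up by the factor $1/a$ in space and time, around a randomly chosen hole
and instant. The limit is stationary in law in the fast time $s$. Its density
is a Young measure, that is, a family of probability measures on $[0,\infty)$
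indexed by $(s,x)$. We denote its variable by $\vr$ and its averages by
$\av{\cdot}$, and we put $q=\vr^\g$, $\bar q=\av q$. The expectation $\E$ of a
function of $s$ includes an average over $s\in(0,1)$.

\begin{defi}\label{def-loc}
A \emph{local flow} with velocity $\xi\in\R^3$ at infinity is a random pair,
consisting of $U\in L^2_{loc}(\R;W^{1,2}_{loc}(\R^3;\R^3))$ and a Young measure,
whose law is invariant under shifts of $s$, and such that:
\begin{itemize}
\item $U=0$ and $\bar q=0$ in $B_1$, $U(s)-\xi\in L^6(\R^3)$, and
$\E\int(|\nabla U|^2+\bar q^2)\,dx<\infty$;
\item $\mu\Delta U+\beta\nabla\Div U=\nu\nabla\bar q$ for $|x|>1$;
\item with $G:=\bar q-\Div U$ and $B:=\vr b'-b$,
\be\label{ren}
\d_s\av b+\Div(\av bU)+\av{B\,(q-G)}=0\quad\text{in }\cD'(\R\times\R^3)
\ee
for $b=\vr$, and for all $b\in C^1([0,\infty))$ that vanish at $0$ and are
eventually constant.
\end{itemize}
\end{defi}

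\begin{Theorem}\label{thm-L}
For every $\g>3$ there is $\ka_0>0$ such that, if $\ka\le\ka_0$, every local
flow has $\bar q=0$.
\end{Theorem}

Smallness of $\ka$ does not make this a contraction argument. The velocity
vanishes on the sphere, its shear vanishes at the front stagnation point, and a
flat film of gas lying there is in neutral equilibrium to leading order. We
show that the mass-weighted mean of the logarithm of the distance to the sphere
decreases, on average in time, unless there is no gas. For a film of height $h$
this functional is essentially the entropy $\int h\log h$, familiar from porous
medium and thin film equations. No regularity or graph structure of the film is
assumed.

\subsection{Weak solutions}

\begin{defi}
A \emph{finite energy weak solution} in $\Omega_\e$ with data $(\vr_0,\vu_0)$
is a pair $0\le\vr\in C_w([0,T];L^\g)$, $\vu\in L^2(0,T;W^{1,2}_0)$, with
$\vr\vu\in C_w([0,T];L^{2\g/(\g+1)})$ and
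$(\vr,\vr\vu)(0)=(\vr_0,\vr_0\vu_0)$, that solves \eqref{NS} in distributions
and satisfies, for a.e.\ $\tau$,
\be\label{en}
\Big[\int\Big(\frac12\vr|\vu|^2+\frac{\vr^\g}{\g-1}\Big)dx\Big]_{t=0}^{t=\tau}
+\int_0^\tau\!\!\int\bS(\nabla\vu):\nabla\vu\le\int_0^\tau\!\!\int\vr\vf\cdot\vu .
\ee
\end{defi}

Such solutions exist for $\g>3/2$ \cite{L,FNP}. For $\g\ge2$ their zero
extensions solve the continuity equation in $(0,T)\times\R^3$, also in the
renormalized sense; see \cite[Section 3]{LS} and \cite[Lemma 6.9]{NoS}.

\subsection{Main results}

\begin{Theorem}\label{main}
For every $\g>3$ there is $\eta_0=\eta_0(\g)$ such that the following holds if
$\eta\ge\eta_0\mu$. Let $(\vr_\e,\vu_\e)$ be finite energy weak solutions in
$\Omega_\e$ whose data satisfy
\[
\vr_{0,\e}\to\vr_0\ \text{in }L^\g(\Omega),\qquad
\sqrt{\vr_{0,\e}}\,\vu_{0,\e}\to\sqrt{\vr_0}\,\vu_0\ \text{in }L^2(\Omega).
\]

\noindent{\rm(i)} Along a subsequence, $\vr_\e\to\vr$ in
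$L^1((0,T)\times\Omega)$ and in $C_w([0,T];L^\g)$, and
$\vu_\e\rightharpoonup\vu$ in $L^2(0,T;W^{1,2}_0(\Omega))$. The limit solves
weakly in $(0,T)\times\Omega$, with data $(\vr_0,\vu_0)$,
\be\label{NSB}
\d_t\vr+\Div(\vr\vu)=0,\qquad
\d_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla\vr^\g+\vF=\Div\bS(\nabla\vu)+\vr\vf,
\ee
where $\vF\in L^2((0,T)\times\Omega)$ and
\be\label{law}
\vF=\cK\vu\quad\text{a.e.\ in }\{\vr>0\}.
\ee
Inequality \eqref{en} holds with
$\int_0^\tau\!\int(\cK|\vu|^2+c|\vF-\cK\vu|^2)$ added to its left side, where
$c=c(\mu,\eta)>0$.

\noindent{\rm(ii)} Suppose that the Brinkman system, that is \eqref{NSB} with
$\vF=\cK\vu$ and $\vu|_{\d\Omega}=0$, has a solution
$(r,\mathbf U)\in C^1([0,T]\times\overline\Omega)$ with $r>0$,
$\nabla^2\mathbf U\in L^\infty$ and data $(\vr_0,\vu_0)$. Then the whole family
converges to $(r,\mathbf U)$.
\end{Theorem}

\begin{Remark}
The data are not assumed small. Since $\cK<6\pi\mu$, the friction differs from
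the one found in the low Mach number regime \cite{BO}.
\end{Remark}

\begin{Remark}
The theorem has two limitations. The condition $\eta\ge\eta_0\mu$ is
$\ka\le\ka_0$. It is used only in Theorem \ref{thm-L}, and we do not know
whether it can be removed. Also, if the limit contains a vacuum of positive
measure, we cannot exclude fast time oscillations of $\vu_\e$ there, and on
that set we control $\vF-\cK\vu$ only through the energy inequality.
\end{Remark}

\section{The flow around a single hole}

In this section we prove Theorem \ref{thm-L}. Constants may depend on $\g$.
Unless stated otherwise they do not depend on $\ka$ or on the flow.

\subsection{The Lam\'e system outside a ball}

Let $z=|x|-1$, $\bar z=\min(z,1)$, $\hat x=x/|x|$, $c_\ka=1-2\ka$, and
$\cA(U,V)=\int_{|x|>1}\bS(\nabla U):\nabla V$. The classical solution of the
homogeneous Lam\'e system that vanishes on the sphere and tends to $\xi$ is
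\[
W_\xi=\xi-\frac{3}{3+c_\ka}\,\frac{\xi+c_\ka(\xi\cdot\hat x)\hat x}{|x|}
-\frac{c_\ka}{3+c_\ka}\,\frac{\xi-3(\xi\cdot\hat x)\hat x}{|x|^3}.
\]
Kelvin's fundamental solution is
$\frac{2\mu+\beta}{8\pi\mu\nu|x|}(\mathbb I+c_\ka\hat x\otimes\hat x)$.
Comparison with the term of order $|x|^{-1}$ gives
\be\label{drag}
\cA(W_\xi,W_{\xi'})=\cK\,\xi\cdot\xi'.
\ee
Let $W$ be $W_\xi$ for $\xi=-\frac{3+c_\ka}{6\ka}\vn$, and let
$\cos\theta=\hat x\cdot\vn$. In spherical components,
\be\label{W}
W_r=-f_1(z)\cos\theta,\quad W_\theta=f_2(z)\sin\theta,\quad
f_1\simeq\bar z+\frac{\bar z^2}\ka,\quad f_2\simeq\frac{\bar z}\ka,\quad
\Div W=-\frac{\cos\theta}{|x|^2}.
\ee

For $q\in L^2$, let $V[q]\in L^6$ be the solution with $\nabla V\in L^2$ of
$\mu\Delta V+\beta\nabla\Div V=\nu\nabla q$, $V|_{\d B_1}=0$. Put
$G[q]=q-\Div V[q]$, $d_-=|x-y|$ and $d_+^2=d_-^2+(|x|^2-1)(|y|^2-1)$.

\begin{Lemma}\label{lem-ker}
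The kernels of $G[\cdot]$ and $V[\cdot]$ satisfy
\be\label{ker1}
|G(x,y)|\ls\ka\Big(\frac{1_{x,y\in B_2}}{d_+^3}+\frac1{|x|^2|y|^2}\Big),\qquad
|V(x,y)|\ls\frac{\min(1,z/d_-)}{d_-^2}+\frac{\bar z}{|y|^2},
\ee
and, for $x,y\in B_2$,
\be\label{ker2}
\frac{|V(x,y)|}z\ls\frac1{d_-^2d_+},\qquad
\frac{|V_r(x,y)|}z\ls\frac\ka{d_+^3}+\frac z{d_-^2d_+^2}.
\ee
\end{Lemma}

\begin{proof}
For compactly supported $q$ put
\[
\phi=-\int\frac{d_-^{-1}-d_+^{-1}}{4\pi}\,q\,dy,\qquad
H=\int\frac{|x|^2|y|^2-1}{4\pi d_+^3}\,q\,dy,\qquad
I(x)=\int_1^\infty t^{\ka-1}H(tx)\,dt .
\]
Then $\Delta\phi=q$, the functions $H,I$ are harmonic,
$x\cdot\nabla I=-H-\ka I$, and $\nabla\phi+Hx=0$ on $\d B_1$. With
$c_1=(3-2\ka)(1-\ka)$, substitution shows that
\[
V[q]=\nabla\phi+Hx+\tfrac12(|x|^2-1)\nabla(c_1I-c_\ka H),\qquad
G[q]=-\ka\big(2x\cdot\nabla H+(4+c_\ka)H-c_1I\big).
\]
For $|x||y|\ge2$ expand in Legendre polynomials. The terms of degree zero cancel
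in $G$ and in the image part of $V$, and the other terms obey \eqref{ker1}. For
$x,y\in B_2$ we have $|G|\ls\ka d_+^{-3}$ and $|\nabla_x^jV|\ls d_-^{-2-j}$. On
the sphere, $V=0$ and $\d_rV_r=\Div V=-G$. If $d_-\ge2z$, then $d_+\simeq d_-$
and we use Taylor's formula along the radius. Otherwise $d_+\simeq z$ and the
bound $|V|\ls d_-^{-2}$ suffices.
\end{proof}

Let $\cT$ be the operator with kernel $d_+^{-3}$ on $B_2\setminus B_1$, and let
$\zz=\ka z/(\ka+z)$. Suppose the angular integrals of a kernel are bounded by
$\omega(z,h)$, where $h=|y|-1$ and $\omega$ is homogeneous of degree $-1$. By
Minkowski's inequality, its norms on $L^m(z\,dx)$ and $L^m(\zz\,dx)$ are at
most $C\int_0^\infty\omega(1,h)(h^{-1/m}+h^{-2/m})\,dh$. Without weight, only
$h^{-1/m}$ is needed. For $d_+^{-3}$ and $d_-^{-2}d_+^{-1}$ we may take
$\omega=\frac1{z+h}\log\frac{2(z+h)}{|z-h|}$. For $zd_-^{-2}d_+^{-2}$ there is
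an extra factor $\frac z{z+h}$. Hence $\cT$ is bounded on $L^m$ for
$1<m<\infty$. Moreover, for $m\ge4$ and $q$ supported in $B_2$, in either
weighted norm on $B_2\setminus B_1$,
\be\label{wt}
\|\cT q\|+\|V[q]/z\|\le C_m\|q\|,\qquad\|V_r[q]/z\|\le(C_0+C_m\ka)\|q\|,
\ee
with $C_0$ \emph{independent of $m$}. The same argument works in a half-space.

\subsection{Thin films in a half-space}

Here $x=(x',z)$ and $y=(y',h)$ lie in $\R^3_+$, and
\[
\bar y=(y',-h),\quad r=|x'-y'|,\quad t=z+h,\quad d_-=|x-y|,\quad d_+=|x-\bar y|.
\]
We write $\cT$ again for the operator with kernel $d_+^{-3}$. Convolutions are
horizontal. We use the probability densities on $\R^2$
\[
P_t=\frac{t}{2\pi(t^2+r^2)^{3/2}},\qquad
Q_t=P_t-t\d_tP_t=\frac{3t^3}{2\pi(t^2+r^2)^{5/2}}.
\]
With $k(x,y)=Q_z(x'-y')/z$, put
\[
H[F](x)=\int P_{z+h}(x'-y')F(y)\,dy,\qquad w[F](y)=\int_{z>h}k(x,y)F(x)\,dx.
\]
The function $H[F]$ is harmonic and $|\nabla H[F]|\ls\cT|F|$. By Hardy's
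inequality, $w$ is bounded on $L^p$ and $L^p(z\,dx)$ for $1\le p<\infty$.

The Stokes flow of a point source above a no-slip wall (see \cite{BC}) is
\[
\bK(x,y)=-\nabla_x\frac{d_-^{-1}-d_+^{-1}}{4\pi}+P_t\vn-z\nabla_xP_t
=\frac{x-y}{4\pi}\big(d_-^{-3}-d_+^{-3}\big)+\frac{3zt\,(x-\bar y)}{2\pi d_+^5}.
\]
From these formulas, $\Div\bK F=F$, $\|\nabla\bK F\|_2\ls\|F\|_2$, and
\be\label{K}
|\bK(x,y)|\ls\frac{zt}{d_-^2d_+^2},\qquad\int\bK(x,y)\,dy'=1_{h<z}\,\vn .
\ee

Let $0<z_*<1$ and $L\ge1$ satisfy $Lz_*^{9/10}\le1$. Let $\ze=\ze(x')\in[0,2]$
be $L$-Lipschitz and supported in the unit disc. Let $0\le\chi\le1$ and $q\ge0$
be supported in $\{|x'|\le1,\ z\le z_*\}$, and let
$\int z(\chi+q+q^{10})\le\cY<\infty$. Define
\begin{gather*}
f=q-\chi,\quad H=H[q],\quad\vv_0=\bK\chi-z\vn,\quad
\vv=\vv_0+\bK f+2\ka z\nabla H,\quad w_\ze=\ze\,w[\ze\chi],\\
\cD=\int w_\ze(1-\chi),\qquad\cN=L\cY,\qquad
\cF=\cD+\cN+\int(\ze^2+w_\ze)f^2 .
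\end{gather*}
If $\chi$ is the indicator of the gas, $\cD$ measures the vacuum that lies lower
than nearby gas. Horizontal oscillation is measured by
\[
o(x)=\int\frac{z^2}{(z+r)^4}\,|(\ze\chi)(x',z)-(\ze\chi)(y',z)|\,dy',\qquad
\cO(x)=\int_{z/2}^\infty o(x',h)\,\frac{dh}h .
\]

\begin{Proposition}\label{film}
The following estimates hold.

\noindent{\rm(a)} $\int\ze^2\chi\,\vv_0\cdot\vn/z\le-c\cD+C\cN$.

\noindent{\rm(b)} $\|\cO\|_2^2\ls\cD+\cN$.

\noindent{\rm(c)} $\int(\ze^2\chi+w_\ze)|\nabla H|^2\ls\cF$.

\noindent{\rm(d)} $\int_{z<z_*}\ze^2|\d_3\bK f|^2\ls\int\ze^2f^2+\cN$ and
$\int\ze^2\chi|\vv/z|^2\ls\cF$.

\noindent{\rm(e)} For fields $\delta$ vanishing on $\{z=0\}$, let
$\cL(\delta)=\int\ze\,(\ze\chi\vn/z+\nabla w[\ze\chi])\cdot\delta$. Then
\[
|\cL(\delta)|\ls\cF^{1/2}\|\ze\d_3\delta\|_{L^2(z<z_*)},\qquad
|\cL(z\nabla H)|\ls\cF .
\]
\end{Proposition}

\begin{proof}
We first record how to handle the cut-off. For $F\ge0$,
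\be\label{col}
\Big(\int_0^\infty F\,dz\Big)^2\ls\int_0^\infty z(F+F^{10})\,dz .
\ee
To see this, split the left integral at the square root of the right side and
use H\"older's inequality. Let $J(x)=\int d_-^{-2}(\chi+q)(y)\,dy$ and
$\ell(z)=\log(16z_*/z)$, so that $w[\chi]\le\ell\,1_{z<z_*}$. From
$d_-^{-2}\le r^{-2+1/40}|z-h|^{-1/40}$, the inequalities of Minkowski and
Young, and \eqref{col},
\be\label{J}
\int_{|x'|<1,\,z<8z_*}\ell^2(J^2+z^2\chi)\ls z_*^{19/20}\cY\le L^{-2}\cN .
\ee
If an operator has a kernel bounded by $Cd_-^{-3}$, its commutator with $\ze$,
applied to $\chi$ or $f$, is $O(LJ)$. By \eqref{J}, such an error has square
integral $O(\cN)$.

Next, for $F\in\{1,f^2,|\nabla H|^2\}$,
\be\label{swap}
L^2\iint_{h<8z}\chi(x)\,zP_z(x'-y')\,F(y)\,dx\,dy\ls L^2z_*\cY\le\cN .
\ee
This is clear for $F=1$. In the other cases $\int hF^5\ls\cY$. The function
$w_1(y)=\int_{z>h/8}P_z(x'-y')\chi(x)\,dx$ satisfies
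$\int h(w_1/h)^{5/4}\ls\int z\chi$ by Hardy's inequality, and H\"older's
inequality gives \eqref{swap}. Now $r^2k\ls zP_z$ and
$\ze(x)^2+\ze(y)^2\le2\ze(x)\ze(y)+L^2r^2$. So in an integral of
$\chi(x)k(x,y)F_1(y)$ over $\{h<8z\}$ or a subset of it, with $0\le F_1\le F$,
the weights $\ze(x)^2$, $\ze(x)\ze(y)$ and $\ze(y)^2$ are interchangeable, up
to a constant factor and an error $O(\cN)$. We call this \emph{moving $\ze$}.
It also applies to iterated kernels, since $Q_z*Q_z\ls Q_z$ and
$Q_z*P_z\ls P_z$.

\smallskip\noindent\emph{Proof of} (a). By \eqref{K}, the left side equals
\[
-\iint_{h<z}\ze(x)^2\chi(x)(1-\chi(y))\frac{\bK_3(x,y)}z
+\iint_{h<z}\ze(y)^2\chi(x)\chi(y)\frac{\bK_3(y,x)}h .
\]
In the second integral replace $\ze(y)^2$ by $\ze(x)^2$. This costs
$CL\int z\chi$, because $\int r|\bK(y,x)|h^{-1}dy'\ls1$. Then replace $\chi(y)$
by $\chi(y)-1$, which costs nothing by \eqref{K}. We obtain
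$-\mathcal I(\mathsf M)+O(\cN)$, where
\[
\mathcal I(\mathsf M)=\iint_{h<z}\ze(x)^2\chi(x)(1-\chi(y))\,\mathsf M,\qquad
\mathsf M=\frac{3t^2}{\pi d_+^5}-\frac{(z-h)^2}{4\pi zh}\big(d_-^{-3}-d_+^{-3}\big).
\]
The kernel $\mathsf M$ changes sign, and we must absorb its negative part. Let
$\mathsf m=t^2/(\pi d_+^5)=\frac2{3t}Q_t\simeq k$, $\tau=(z-h)/t$ and
$\sigma=d_-/d_+\in[\tau,1)$. Since $d_+^2-d_-^2=4zh$,
\[
\frac{\mathsf M}{\mathsf m}=3-\frac{\tau^2}{\sigma^3}-\frac{\tau^2}{\sigma(1+\sigma)}
\ge3-\frac{\tau^2}{\sigma^3}-\frac\sigma{1+\sigma}.
\]
The right side is at least $\frac23$ if $\sigma\ge\frac12$, and at least
$\frac83-\tau^2/\sigma^3$ otherwise. Thus
\[
\mathsf M\ge\tfrac23\mathsf m-\mathsf N,\qquad
\mathsf N=\mathsf m\,(\tau^2/\sigma^3-2)_+ .
\]
On the support of $\mathsf N$ we have $\tau=v^3/2$ with $v\le1$, and
$\sigma\le v^2/2$. There
\[
\frac{r^2}{t^2}=\frac{\sigma^2-\tau^2}{1-\sigma^2}\le\frac{v^4-v^6}3\le\frac4{81}.
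\]
For fixed $z,h$, the image of the measure $Q_t\,dy'$ under $\sigma$ is
$3\sigma(1-\sigma^2)^{1/2}(1-\tau^2)^{-3/2}d\sigma\le3\sigma\,d\sigma/(1-\tau^2)$.
Hence $\int\mathsf N\,dy'=\frac2{3t}n(\tau)$ with
\[
n(\tau)\le\frac3{1-\tau^2}\cdot\frac{v^3(1-v)^2(2+v)}4
\le\frac{1-2\tau}{9(1-\tau^2)}\le\frac{e^{-2\tau}}9 .
\]
We used $v(1-v)(2+v)\le1-v^3$ and $v^2(1-v)\le4/27$.

For every point $p$,
\[
\chi(x)(1-\chi(y))\le\chi(x)(1-\chi(p))+\chi(p)(1-\chi(y)).
\]
Take $p=(p',t/2)$ and average in $p'$ with density $Q_t(p'-\frac{x'+y'}2)$.
Since $|\nabla\log Q_t|\le\frac5{2t}$ and $r/2\le t/9$, centring this density
at $x'$ or at $y'$ costs a factor at most $e^{5/18}<\frac43$. The pairs $(x,p)$
and $(p,y)$ have height sums $t_\pm=t(1\pm\tau/2)$, and
\[
Q_t\le(t_+/t)^2Q_{t_+},\qquad Q_t\le(t/t_-)^3Q_{t_-}.
\]
Changing the variable $h$, respectively $z$, to $t/2$ gives a Jacobian $2$.
So the two new pairs carry the kernel $\mathsf m$ multiplied by at most
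\[
\tfrac83\,n(\tau)(1+\tau/2)^3\le\tfrac8{27}\qquad\text{and}\qquad
\tfrac83\,n(\tau)(1-\tau/2)^{-2}\le\tfrac8{27}.
\]
Replacing $\ze(x)^2$ by $\ze(p)^2$ for the second pair costs $CL\int z\chi$.
Therefore $\mathcal I(\mathsf N)\le\frac{16}{27}\mathcal I(\mathsf m)+C\cN$,
and $\mathcal I(\mathsf M)\ge\frac2{27}\mathcal I(\mathsf m)-C\cN$. Moving
$\ze$ gives (a).

\smallskip\noindent\emph{Proof of} (b). For functions $u_1,u_2$ from an interval
to $[0,1]$, both $u_1$ and $1-u_2$ dominate $(u_1-u_2)_+$. Hence
\[
\Big(\int(u_1-u_2)_+\Big)^2\le2\iint_{l<h}u_1(h)(1-u_2(l))\,dl\,dh .
\]
Apply this, in both orders, to $\chi(x',\cdot)$ and $\chi(y',\cdot)$ on
$(z,2z)$. Also use
\[
|(\ze\chi)(x',h)-(\ze\chi)(y',h)|\le\sqrt{\ze(x')\ze(y')}\,
|\chi(x',h)-\chi(y',h)|+Lr\big(\chi(x',h)+\chi(y',h)\big)
\]
and the Cauchy--Schwarz inequality in $y'$, noting that
$\int z^4(z+r)^{-8}Q_z^{-1}dy'\ls1$. For $\bar o(x)=z^{-1}\int_z^{2z}o(x',h)\,dh$
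this gives $\|\bar o\|_2^2\ls\cD+L^2\int z^2\chi$. Since
$\cO\ls\int_{z/4}^\infty\bar o\,dh/h$, Hardy's inequality proves (b).

\smallskip\noindent\emph{Proof of} (c). Let
$\cH_j(x)^2=\int_{h<jz}k(x,y)|\nabla H(y)|^2dy$. By the mean value property,
\be\label{mv}
|\nabla H(x',h)|\ls(z/h)^{3/2}\cH_2(x)\qquad(0<h\le z).
\ee
After moving $\ze$, it is therefore enough to prove
\be\label{H8}
\iint_{h<8z}\chi(x)k(x,y)\ze(y)^2|\nabla H(y)|^2\ls\cF,
\qquad\text{which also gives}\quad\int\ze^2\chi\cH_8^2\ls\cF .
\ee
Fix $z$ and denote source points by $p=(p',l)$. A constant horizontal layer does
not contribute to $\nabla H$. We may thus treat the sources $\chi1_{l>z/2}$,
$f$, and $-(1-\chi)1_{l<z/2}$ separately.

For the first source, commute $\ze$ inside and let $F_z=H[\ze\chi1_{l>z/2}]$.
The kernel $\nabla'P_{h+l}$ has mean zero and is $O(l(l+|y'-p'|)^{-4})$, so
$|\nabla'F_z(y)|\ls\cO(y',z)$. By Plancherel's theorem,
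$\|\d_3F_z(\cdot,h)\|_2=\|\nabla'F_z(\cdot,h)\|_2$. This source contributes
$O(\|\cO\|_2^2+\cN)$ to \eqref{H8}.

Next take the other two sources on the set $\{l<z/2,\ |p'-y'|<z\}$. There
$k(x,y)\simeq k(x,p)$, and the commutator with $\ze$ is $O(LJ+Lz)$. As $\cT$ is
bounded on $L^2$, the contribution is at most
\[
C\iint_{l<z}\chi(x)k(x,p)\ze(p)^2(1-\chi+f^2)(p)+C\cN\ls\cF .
\]
The remaining part of $f$ gives at most $C\cT(\ze|f|)(y',z)+CLJ(y)$, and
contributes $O(\|\ze f\|_2^2+\cN)$.

The remaining part of $1-\chi$ gives at most $C\ze\,P_z*\omega_z$. Here and below
\[
\omega_z=\frac1z\int_0^{z/2}(1-\chi)\,dl,\qquad
\bar F_z=Q_z*\frac2z\int_{z/2}^zF\,dl .
\]
Since $\omega_z\le\bar\chi_z\omega_z+1-\bar\chi_z$ and $P_t=Q_t+t\d_tP_t$,
\[
P_z*\omega_z\le P_z*(\bar\chi_z\omega_z)+Q_z*(1-\bar\chi_z)
-z\,(\d_tP_t)|_{t=z}*\bar\chi_z .
\]
Commute $\ze$ inside the first and third terms, with error $O(LJ(y',z))$. The
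first then contributes at most $C\int\ze^2\bar\chi_z\omega_z\ls\cD+\cN$. By
Plancherel's theorem, the third contributes at most
$C\|z\nabla'\overline{(\ze\chi)}_z\|_2^2\ls\|\cO\|_2^2$. The second term lies in
$[0,1]$. We drop its square and use $Q_z*Q_z\ls Q_z$ to bound its contribution
by $C(\cD+\cN)$. This proves \eqref{H8}.

\smallskip\noindent\emph{Proof of} (d). The first estimate follows by commuting
$\ze$ with $\d_3\bK$. By Hardy's inequality and (c), it remains to estimate
$\vv_0/z=\int z^{-1}\bK(x,y)(\chi(y)-1_{h<z})\,dy$.

The levels $h<z/2$ give at most $C\int_{h<z}z(z+r)^{-4}(1-\chi)$. The square of
this is at most $C\int_{h<z}k(1-\chi)$, which is acceptable. On the levels
$h>z/2$, commute $\ze$ onto $\chi$, with error $O(LJ)$. By \eqref{K}, the
levels $h>2z$ then give $O(\cO(x))$. For $z/2<h<2z$, subtract from
$(\ze\chi)(y)$ the number $Q_z*(\ze\chi)(\cdot,h)(x')$. The difference is
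$O(o(y))$ if $r<z$. Otherwise it is at most
$|(\ze\chi)(y)-(\ze\chi)(x',h)|+Co(x',h)$. So by \eqref{K} these levels give at
most a constant times
\[
\ze(1-\bar\chi_z)+Lz+\cO(x)+\frac1z\int_{r<z,\ z/2<h<2z}\frac{o(y)}{d_-^2}\,dy .
\]
The last term has $L^2$ norm $O(\|\cO\|_2)$. Indeed, on each dyadic layer use
$\|d_-^{-2}\|_{L^2(dz)}\ls r^{-3/2}$, Minkowski's inequality, and Young's
inequality in $x'$. Finally $\int\ze^2\chi(1-\bar\chi_z)\ls\cD+\cN$.

\smallskip\noindent\emph{Proof of} (e). Define $o_Q\ls o$ like $o$, but with the
kernel $Q_z$. Since $\d_3w[F]=-Q_z*F/z$ and $|\nabla Q_z|\ls Q_z/z$,
\[
|\cL(\delta)|\ls\int\ze\,o_Q(x)\Big(\frac{|\delta(x)|}z
+\frac1{z^2}\int_0^z|\delta(x',h)|\,dh\Big)dx .
\]
This is at most $C\int_{z<z_*}\ze\,\cO\,|\d_3\delta|$, which proves the first
claim. For $\delta=z\nabla H$, \eqref{mv} gives the bound $C\int\ze o_Q\cH_2$.
Inserting $1=(1-\bar\chi_z)+\bar\chi_z$, we get
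\[
\int\ze o_Q\cH_2\ls\int\ze\big(\ze\chi+Q_z*(\ze\chi)\big)
\big(1-\bar\chi_z+\cH_2^2\big)+\int\ze\,o\,\bar\chi_z\cH_2 .
\]
The first integral is $O(\cF)$ by moving $\ze$ and \eqref{H8}. For the second,
let $\chi^\sharp_z=Q_z*z^{-1}\int_{z/4}^z\chi\,dl$. For $z<z'<2z$ we have
$\bar\chi_z\cH_2(\cdot,z)\ls\chi^\sharp_{z'}\cH_2(\cdot,z')$. Averaging in $z'$
bounds the second integral by
\[
C\int\ze\,\cO\,\chi^\sharp_z\cH_2\ls\|\cO\|_2
\Big(\int\ze^2\chi\cH_8^2+\cN\Big)^{1/2}\ls\cF .\qedhere
\]
\end{proof}

\subsection{The Liouville theorem}

\begin{proof}[Proof of Theorem \ref{thm-L}]
We have $U=W_\xi+V$ with $V=V[\bar q]$. The problem is invariant under rotations
and under the scaling $(U,q,s)\mapsto(\lambda U,\lambda q,s/\lambda)$. If
$\xi\ne0$ we may therefore assume
\[
U=W+V,\qquad G=|x|^{-2}\cos\theta+G[\bar q].
\]
The case $\xi=0$ is settled in Step 1. By stationarity, \eqref{ren} gives
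\be\label{id}
\E\int\av b\,U\cdot\nabla\psi=\E\int\psi\av{B(q-G)}
\ee
for compactly supported Lipschitz $\psi=\psi(x)$. By approximation, this extends
to the other $b$ and $\psi$ used below once their moments are known to be
finite. The exponent $m\ge100$ is fixed in Step 3, independently of $\ka$.

\medskip\noindent\textbf{Step 1. Bounds uniform in time.} We claim that almost
surely, for a.e.\ $s$,
\be\label{unif}
\int\av{q^{5/2}+q^{2m}}\,dx\ls1 .
\ee
Let $B\ge0$ be continuous, nondecreasing, eventually constant, and zero for
$q\le\lambda$. It belongs to $b=\vr\int_0^\vr B(t)t^{-2}dt$, and
$b\le Bq/\lambda$. Use \eqref{id} with $\psi_j=(1+|x|/j)^{-2}$. As $j\to\infty$,
the term with $W$ is absorbed by $\E\int\psi_j\av{Bq}$, because
$|\nabla\psi_j|\le2\psi_j/j$. The term with $V$ tends to zero, because
$\|V\cdot\nabla\psi_j\|_2$ tends to zero and is at most $C\|V\|_6$. Hence
$\E\int\av{Bq}\le\E\int\av B|G|<\infty$. Letting $B\uparrow q$, we obtain
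$\E\int\av{q^2}\le\E\int\bar q|G|<\infty$. If $\xi=0$, then
$\|G\|_2\ls\ka\|\bar q\|_2$, and so $\bar q=0$.

In general it follows that
\be\label{ode}
\frac d{ds}\int\av b+\int\av{Bq}=\int\av BG,
\ee
also for unbounded nondecreasing $B\le Cq$ vanishing near zero. Let
$N=\int\av{\min(q,1)^{5/2}}$, which has finite expectation. Take
$B=(q-\lambda)_+$ with $\lambda\le1$, and let $b_\lambda$ be the corresponding
$b$. By \eqref{ker1}, $\|G\|_2^2\ls1+\ka^2(N+\int\av{Bq})$. Thus
\[
\frac d{ds}\int\av{b_\lambda}+\frac\lambda4\int\av{b_\lambda}\ls1+\ka^2N .
\]
Since $b_\lambda\gtrsim q$ for $q\ge2\lambda$, we have
$\min(q,1)^{5/2}\ls\int_0^1b_\lambda\lambda^{1/2}d\lambda$. For small $\ka$ we
conclude that $N\le C+\frac12\pi*N$. Here $\pi$ is the probability density on
$s>0$ proportional to $\int_0^1\lambda^{1/2}e^{-\lambda s/4}d\lambda$.
Stationarity gives $\E(N-2C)_+\le\frac12\E(N-2C)_+$, so $N\le2C$. Then also
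$\int\av{b_1}\ls1$, and $|G|\ls|x|^{-2}+\ka\cT\bar q$.

Now take $B=(q-1)_+\min(q,j)^{2m-1}$ with $j\ge2$, and
$\Psi(t)=t^2\min(t,j)^{2m-1}$. Split a function $F$ at the level $j$ and use the
$L^2$ and $L^{2m+1}$ bounds of $\cT$. This gives
$\int\Psi(\cT F)\ls\int_{B_2}\Psi(F)$, uniformly in $j$. We have
$B|G|\le\frac12Bq+\Psi(2|G|)$. Since $\Psi$ is comparable to a convex function,
$\int\Psi(2|G|)\ls1+\ka^2\int\av{Bq}$. So \eqref{ode} yields
$\frac d{ds}\int\av b+\frac14\int\av b\ls1$, whence $\int\av b\ls1$. Letting
$j\to\infty$ proves \eqref{unif}.

\medskip\noindent\textbf{Step 2. The gas lies close to the sphere.} Let
$\alpha_0\ls1$ be an essential upper bound for $\|\bar q\|_{5/2}+\|\bar q\|_m$.
By \eqref{ker1}, $|V|\ls\alpha_0\bar z^{1-3/m}$. Put
$\Lambda_\pm=-z\cos\theta\pm c_0z^2/(1+z)$. For a small constant $c_0$,
\eqref{W} gives
\[
W\cdot\nabla\Lambda_\pm\ge\tfrac12f_1\cos^2\theta-2c_0^2\bar z^2f_1
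+\frac{zf_2}{|x|}\sin^2\theta\gtrsim\frac{\bar z^2}\ka .
\]
Hence $U\cdot\nabla\Lambda_\pm\gtrsim\bar z^2/\ka$ for
$z\ge\delta_0:=C(\ka\alpha_0)^{m/(m+3)}$. This region contains
$\{|\Lambda_\pm|\ge2\delta_0\}$, and in it $|G|\le C(\delta_0)|x|^{-2}$.

Use \eqref{id} with $b=q^2$ and
$\psi=\min\{(-2\delta_0-\Lambda_-)_+,1\}\,e^{-C'\arctan\Lambda_-}$. For large
$C'$, depending on $\delta_0$, we have $U\cdot\nabla\psi+(2\g-1)G\psi\le0$.
Thus $\E\int\psi\av{q^3}=0$, so the gas lies in $\{\Lambda_-\ge-2\delta_0\}$. On
this set $\Lambda_+\to\infty$ as $|x|\to\infty$. We may therefore use
\eqref{id} with $b=\vr$ and $\psi=(j-\max(\Lambda_+,2\delta_0))_+$, for every
$j$. It shows that the gas lies in $\{\Lambda_+\le2\delta_0\}$. Consequently
$z\ls\delta_0^{1/2}$ on the gas, and $z\le4\delta_0$ where
$\cos\theta\ge\frac12$.

In particular the gas lies in $B_2$, and its mass $M=\int\av\vr\le1$ does not
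depend on $s$. Suppose that the theorem fails. Conditioning on a
shift-invariant event, we may assume $M_0<M\le2M_0$ for a number $M_0>0$.
Interpolation with \eqref{unif} then allows $\alpha_0\ls M_0^{1/(2m)}$. So for
small $\ka$ the gas in $\{\cos\theta\ge\frac12\}$ satisfies $z\le z_*/10$, where
\be\label{zs}
z_*:=\ka^{19/20}M_0^{1/(3m)}.
\ee

\medskip\noindent\textbf{Step 3. A fixed fraction lies at the front pole.} Let
$Y=\E\int z\av\vr$. We claim that
\be\label{Y}
M_0^2\ls\E\int z\av{\vr+q^{10}}\ls Y\ls\E\int_{\theta<\ka^{3/4}/4}z\av\vr .
\ee
Let $X=\E\int\zz\av{q^m}$ and $\Gamma=\g(m-1)-1$. With $b=q^{m-1}$ and
$\psi=\zz$, identity \eqref{id} reads
\[
\Gamma X=\E\int\av{q^{m-1}}\Big(\cos\theta\,\big(\Gamma\zz|x|^{-2}-f_1\zz'\big)
+\Gamma\zz\,G[\bar q]+\zz'V_r\Big).
\]
Here $0\le f_1\zz'\le C_1\zz$ and $z\zz'\le\zz$. Fix $m\ge100$ with
$\Gamma\ge4\max(C_0,C_1)$. By \eqref{wt}, the last two terms contribute at most
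$(C_0+C_m\ka)X\le\Gamma X/2$. The first term is nonpositive where
$\cos\theta\le0$. Since $q^{m-1}\le\frac14q^m+C\vr$, we find
\be\label{X}
X\ls\E\int_{\cos\theta>0}z\av\vr .
\ee

Next use $b=\vr$ and $\psi=-(\ka^{-1}+z+z^2/\ka)\cos\theta$. Let
$\varpi=z/\zz=1+z/\ka$ and $\Theta=\varpi+\ka^{-1}\sin\theta$. Then
$W\cdot\nabla\psi\gtrsim z\Theta^2$ and $|\nabla\psi|\ls\Theta$. Two
applications of Young's inequality give
\[
\E\int\av\vr z\Theta^2\ls\E\int\av\vr\,\zz\,\varpi|V/z|^2,\qquad\text{and then}
\qquad\E\int\av\vr z\Theta^2\ls\E\int\av\vr\,\zz\,|V/z|^3 .
\]
For each $\epsilon>0$,
$\av\vr|V/z|^3\le\epsilon\av\vr+C_\epsilon(\av{q^m}+|V/z|^m)$. So \eqref{wt}
yields $\E\int\av\vr z\Theta^2\ls X$. With \eqref{X}, this shows $X\simeq Y$,
and that the region $\ka^{3/4}/4<\theta<\pi/2$ contributes only
$O(\ka^{1/2}Y)$ to the right side of \eqref{X}. The last inequality in
\eqref{Y} follows. The second follows from
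$zq^{10}\le z\Theta^2\vr+\zz q^m$, and the first from \eqref{col}.

\medskip\noindent\textbf{Step 4. Flattening.} Let
\[
\Phi(x',z)=-\vn+\lambda\cdot(x',2-z),\qquad\lambda=\frac4{|x'|^2+(2-z)^2},
\]
on $\{|x'|<1,\ 0<z<\frac1{10}\}$. This map is conformal with factor $\lambda$.
It satisfies $\Phi(0)=\vn$ and $|\Phi|^2-1=2\lambda z$, and its image lies in
$\{\cos\theta\ge\frac12\}$. From now on $x=(x',z)$ denotes these coordinates.
The new $z$ is comparable to the old one, and in the chart the gas lies in
$\{z\le z_*\}$. For a vector field put $U^\flat=(D\Phi)^{-1}U\circ\Phi$. Define
\[
g(x')=\cos\theta(\Phi(x',0)),\qquad\rho_*=\lambda^3g^{1/\g},\qquad
\hat\vr=g^{-1/\g}\vr,\qquad\hat q=q/g,
\]
and set $\hat\vr=\hat q=0$ outside the chart.

Let $\chi_0(t)$ equal $2t$ on $[0,\frac14]$, $1-2(\frac34-t)^2$ on
$[\frac14,\frac34]$, and $1$ for $t\ge\frac34$. Let
$\iota=\chi_0-t\chi_0'\in[0,\chi_0]$. Both functions are evaluated at
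$\hat\vr$. Put
\[
\chi=\av{\chi_0},\qquad\fe=\av{\chi_0(\hat q-1)^2}.
\]
Let $\ze_0(x')$ be a standard radial nonincreasing cut-off, equal to $1$ for
$|x'|\le\frac12\ka^{3/4}$ and to $0$ for $|x'|\ge\ka^{3/4}$. Put
$\varphi=\ze_0^2$ and $\ze=\ze_0\,(g\rho_*|_{z=0})^{1/2}$, so that
$g\rho_*\varphi=\ze^2(1+O(z))$. We apply Proposition \ref{film} with this $\chi$
and $\ze$, with $\av{\hat q}$ in place of $q$, and with
\[
L=C\ka^{-3/4},\qquad\cY=C\int_{B_2\setminus B_1}(|y|-1)\av{\vr+q^{10}}\,dy .
\]
Its hypotheses hold by \eqref{zs}. Note that
$|f|+|\av{\hat\vr}-\chi|\ls\sqrt{\chi\fe}$. Set
\[
A=\ka^{-1/4},\qquad E_0=\E\int\ze^2\fe,\qquad E_1=\E\int w_\ze\fe,\qquad
\cG=\frac Y\ka+\E\cD+E_0+E_1 .
\]
Then $0<\cG<\infty$, $\E\cN\ls\ka^{1/4}\cG$ and $\E\cF\ls\cG$. We shall reach a
contradiction by proving $\cG\ls\ka^{1/8}\cG$.

We work in $\Sigma=\{|x'|\le\ka^{3/4},\ z\le z_*\}$. Let $J$ now be the
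potential with kernel $d_-^{-2}$ of $\av{\vr+q}$, taken over all of the gas.
Estimate \eqref{J} remains valid on $\Sigma$, because by \eqref{col} the gas
outside the chart adds only $O(\cY^{1/2})$ to $J$. Under $\Phi$, both distances
$d_\pm$ are multiplied by exactly $(\lambda(x)\lambda(y))^{1/2}$. Insert this
into the formula for $V$ in Lemma \ref{lem-ker}, and freeze the smooth factors
at $y=x$. The resulting error kernels, including the one from $I$, are
$O(d_-^{-1})$, with $x$-gradient $O(d_-^{-2})$. Therefore
\be\label{dec}
V^\flat=g\,(\bK\av{\hat q}+2\ka z\nabla H+\ve),\qquad\ve|_{z=0}=0,\qquad
|V|+|\nabla\ve|\ls J\quad\text{in }\Sigma .
\ee
Thus $U^\flat=\cW+g(\vv+\ve)$, where $\cW=W^\flat+gz\vn$. The field $\ka W$ is
axisymmetric and smooth uniformly in $\ka$, and $\d_3W^\flat_3=\Div W=-g$ on the
wall. Taylor expansion of the formula for $W$ gives
\be\label{shear}
\cW=\ka^{-1}(\sigma_1zx',-\sigma_2z^2),\qquad
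\sigma_i=1+O(\ka+|x|),\quad|\nabla\sigma_i|\ls1 .
\ee
In particular $|U|\ls Az+|V|$ in $\Sigma$. By Proposition \ref{film}(d), Hardy's
inequality and \eqref{wt},
\be\label{vel}
\int\ze^2\chi\frac{|\vv+\ve|^2}{z^2}\ls\cF,\qquad
\int_\Sigma z\big(|V/z|^{10}+|\bK\chi/z|^{10}\big)\ls\cY .
\ee
We have $q-G=q-\bar q+\lambda^{-3}\Div(\lambda^3U^\flat)$, and
$|\nabla g|\ls\ka^{3/4}$ in $\Sigma$. Hence
\[
q-G+U^\flat\cdot\nabla\log g^{1/\g}=g\,(\hat q-1+\Xi+e_0),\qquad
\Xi=2\ka\d_3H+\Div\ve,\quad|e_0|\ls z+|V| .
\]
By Proposition \ref{film}(c) and \eqref{J},
\be\label{Xi}
\int(\ze^2\chi+w_\ze)(\Xi^2+e_0^2)\ls\ka^2\cF+\cY .
\ee
Apply \eqref{ren} to the $x$-dependent function $g^{1/\g}b(\hat\vr)$, which can
be approximated by sums of products. With $B=\hat\vr b'-b$ and
$D_s=\d_s+U^\flat\cdot\nabla$, we get
\be\label{id2}
\E\int g\rho_*\psi\,\av{B(\hat q-1+\Xi+e_0)}=\E\int\rho_*\av b\,D_s\psi
\ee
for Lipschitz $\psi(x)$ vanishing where $|x'|\ge\ka^{3/4}$.

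\medskip\noindent\textbf{Step 5. The pressure in the gas is nearly $g$.} Take
$\psi=\varphi$ and $b=\hat\vr\int_1^{\hat\vr}\chi_0(t)(t^\g-1)t^{-2}dt$. Then
$b\ge0$, $b^2\ls\vr+q^2$ and $B=\chi_0(\hat q-1)$. By \eqref{shear},
\[
U^\flat\cdot\nabla\varphi\le|\nabla\varphi|\,z\,(C|V/z|-cA)\ls LA^{-4}z|V/z|^5 .
\]
So the right side of \eqref{id2} is at most $CY$, by \eqref{vel}. With
\eqref{Xi} we conclude that
\be\label{E0}
E_0\ls\ka^2\cG+Y\ls\ka\cG .
\ee

\medskip\noindent\textbf{Step 6. A test function depending on the flow.} We
claim that \eqref{id2} holds for $\psi=w_\ze/(g\rho_*)$, and that
\be\label{corr}
\Big|\E\int w_\ze\av{B(\hat q-1+\Xi+e_0)}\Big|\ls\ka^{1/5}\cG
\qquad\text{for }B=\iota\text{ and for }B=\iota(\hat q-1).
\ee
These $B$ belong to $b=\hat\vr-\chi_0$ and
$b=\hat\vr\int_1^{\hat\vr}\iota(t)(t^\g-1)t^{-2}dt$. In both cases
$|b|\ls\chi_0|\hat q-1|$, so $|\av b|\ls\sqrt{\chi\fe}$.

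The equation for $\chi_0$ gives $\d_s(\ze\chi)+\Div(\ze\chi U^\flat)=S$, where
\[
S=\chi U^\flat\cdot(\nabla\ze-\ze\nabla\log\rho_*)
+\ze g\av{\iota(\hat q-1+\Xi+e_0)}.
\]
By \eqref{J} and \eqref{Xi}, $\E\|S\|_2^2\ls A^2\cG$. Write
\[
D_sw[\ze\chi]=w[S]+\mathcal C(g(\vv+\ve))+\mathcal C(\cW),\qquad
\mathcal C(u)=u\cdot\nabla w[\ze\chi]-w[\Div(\ze\chi u)].
\]
Integration by parts gives $|w[\Div F]|\ls Q_z*|F|/z+w[|F|/z]$. Also
$|\nabla w[\ze\chi]|\ls\ze/z+L\ell$, and $|\vv+\ve|\ls z+J$. So \eqref{vel} and
\eqref{J} imply $\int_\Sigma\chi|\mathcal C(g(\vv+\ve))|^2\ls\cF$.

For the shear we use
\[
\mathcal C(\cW)(y)=\int(\ze\chi)(x)\big(\cW(x)\cdot\nabla_x+\cW(y)\cdot\nabla_y\big)
\big(k(x,y)1_{z>h}\big)\,dx .
\]
Split $\cW'(x)-\cW'(y)$ into $\cW'(y',z)-\cW'(y',h)=O(Az)$ and a remainder
$O(zr/\ka)$. The first part does not depend on $x'$, and $\nabla Q_z$ has mean
zero, so this part gives $O(A\cO(y))$. The remainder and the term
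$\cW_3\d_zk$ give $O(\ka^{-1}w[z\chi])$. The derivative of $1_{z>h}$ gives
$O(\ka^{-1}hQ_h*\chi)$. Since $\ka^{-2}\int z^2\chi\le A^2\cY/\ka$, Proposition
\ref{film}(b) yields
\be\label{Dw}
\E\int_\Sigma\chi\,|D_sw[\ze\chi]|^2\ls A^2\cG .
\ee

The same formulas show that $\psi$ is bounded and locally $W^{1,2}$ in $(s,x)$
away from the wall. A cut-off at height $\epsilon$ creates the error
$\E\int_{z\simeq\epsilon}|\av b|\,\ell\,|U|/z$, which tends to zero by
\eqref{unif} and Hardy's inequality. As $\int\rho_*\av b\psi$ is stationary,
\eqref{id2} holds for this $\psi$.

Finally $w[\ze\chi]\le\ze\ell+CLz_*$, so in $\Sigma$
\[
|D_s\psi|\ls\ze|D_sw[\ze\chi]|+\ze L\ell|U|+L^2z_*|U| .
\]
By \eqref{Dw}, \eqref{J} and \eqref{E0}, the first two terms contribute
$O(AE_0^{1/2}\cG^{1/2})=O(\ka^{1/4}\cG)$ to \eqref{id2}. By \eqref{vel} and
$|b|\ls\vr+q$, the third contributes $O(L^2z_*AY)=O(\ka^{-4/5}Y)$. This proves
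\eqref{corr}.

The explicit form of $\chi_0$ gives
$\fe\ls\av{\iota(\hat q-1)^2}+1-\chi$ and $1-\av\iota\ls1-\chi+\fe$. The first
of these bounds, the second case of \eqref{corr}, and \eqref{Xi} imply
\be\label{E1}
E_1\ls\E\cD+\ka^{1/5}\cG .
\ee

\medskip\noindent\textbf{Step 7. The logarithm of the height.} Let
$z_0=(\ka M_0^2)^4$. Use \eqref{id2} with $b=\hat\vr$ and
$\psi=\varphi\log_+(z/z_0)$:
\[
0=\E\int\rho_*\av{\hat\vr}\Big(\varphi\,1_{z>z_0}\frac{U^\flat_3}z
+\log_+\frac z{z_0}\;U^\flat\cdot\nabla\varphi\Big).
\]
By \eqref{unif} and Hardy's inequality,
$\|\av\vr\|_4+\|U_3^\flat/z\|_{L^2(\Sigma)}\ls1$. Removing $1_{z>z_0}$ therefore
costs $Cz_0^{1/4}\ls\ka Y$. By \eqref{shear} and \eqref{Y}, the term with
$\cW_3$ is at most $-cY/\ka$. Also $\cW\cdot\nabla\varphi\le0$.

We have $\log(1/z_0)\ls\log(1/z_*)\ls z_*^{-1/40}$ and
$\av{\hat\vr}\ls\chi+\sqrt{\chi\fe}$. So the remaining part of the logarithmic
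term is at most
\[
CLz_*^{-1/40}\,\E\int\ze\big(\chi|\vv+\ve|+\sqrt\fe\,J\big)
\ls(\E\cN)^{1/2}\cG^{1/2}\ls\ka^{1/8}\cG,
\]
by \eqref{J} and \eqref{vel}. Replacing $g\rho_*\varphi\av{\hat\vr}$ by
$\ze^2\chi$ in the term with $\vv+\ve$ costs $C(E_0+\E\cN)^{1/2}\cG^{1/2}$.
Write $\vv+\ve=\vv_0+\delta$, with $\delta=\bK f+\ve+2\ka z\nabla H$.
Proposition \ref{film}(a) now gives
\be\label{last}
c\Big(\frac Y\ka+\E\cD\Big)\le\E\int\ze^2\chi\frac{\delta_3}z+C\ka^{1/8}\cG .
\ee

The integral on the right is linear in $\delta$, so it needs a cancellation.
Integrating by parts,
\[
\int\ze^2\chi\frac{\delta_3}z
=\cL(\delta)+\int w[\ze\chi]\,\nabla\ze\cdot\delta+\int w_\ze\Div\delta .
\]
By Proposition \ref{film}(d),(e) and \eqref{E0},
$\E|\cL(\delta)|\ls\ka^{1/8}\cG$. Since $\delta=V^\flat/g-\bK\chi$ and
$\int zw[\chi]^{10/9}\ls\cY$, the second term is $O(\cN)$ by \eqref{vel}. In the
same way $\int w_\ze|e_0|\ls\cY$.

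In the third term, $\Div\delta=f+\Xi$. We have
$\hat q-\chi_0\le\iota(\hat q-1)$. This is an equality for $\hat\vr\ge\frac34$.
For $\hat\vr\le\frac34$, concavity of $\chi_0$ gives
$\chi_0-\iota=\hat\vr\chi_0'\ge\hat\vr(1-\iota)\ge\hat q(1-\iota)$. Hence
\[
\Div\delta\le\av{\iota(\hat q-1+\Xi+e_0)}+|e_0|+(1-\av\iota)|\Xi| .
\]
The first term on the right is controlled by the first case of \eqref{corr}. By
\eqref{Xi}, the last one satisfies
\[
\E\int w_\ze(1-\av\iota)|\Xi|\ls(\E\cD+E_1)^{1/2}(\ka\cG)^{1/2}\ls\ka^{1/2}\cG .
\]
Thus \eqref{last} becomes $Y/\ka+\E\cD\ls\ka^{1/8}\cG$. Together with
\eqref{E0} and \eqref{E1}, this gives $\cG\ls\ka^{1/8}\cG$, which is impossible
for small $\ka$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We choose $\eta_0$ so that $\ka\le\ka_0$. Constants may now depend on $\mu$,
$\eta$ and the data, but not on $\e$.

\subsection{Uniform bounds}

The energy inequality bounds $\vr_\e$ in $L^\infty L^\g$,
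$\sqrt{\vr_\e}\vu_\e$ in $L^\infty L^2$, and $\vu_\e$ in $L^2W^{1,2}_0$. Hence
$\vr_\e\vu_\e$ is bounded in $L^2L^{6\g/(\g+6)}$, and $6\g/(\g+6)>2$.

Let $a\le r\le\e/2$. Since $\vu_\e=0$ in $B(x_k,a)$, the Sobolev--Poincar\'e
inequality gives
$\|\vu_\e\|^2_{L^6(B(x_k,r))}\ls\frac ra\|\nabla\vu_\e\|^2_{L^2(B(x_k,r))}$.
Consequently
\be\label{kin}
\sum_k\int_0^T\!\!\int_{B(x_k,r)}\vr_\e|\vu_\e|^2\ls\frac{r^{3-3/\g}}a .
\ee

\subsection{The pressure near the holes}

Let $N_j=\bigcup_kB(x_k,ja)$, so that $|N_j|\ls j^3a^2$.

\begin{Lemma}\label{lem-p}
For each $j\ge2$ and all sufficiently small $\e$,
$\int_0^T\!\int_{N_j}\vr_\e^\g\le Cj^{3/2}a$, with $C$ independent of $j$.
\end{Lemma}

\begin{proof}
Fix $\vartheta\in C_c^\infty(B_3;[0,1])$ with $\vartheta=1$ on $B_2$. With
$r_k=|x-x_k|$, test the momentum equation by
\[
v=\sum_k\vartheta\Big(\frac{8(x-x_k)}\e\Big)\big(\min(r_k,ja)^3-a^3\big)
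\frac{x-x_k}{3r_k^3}.
\]
This field is Lipschitz and vanishes on $\d\Omega_\e$. In $\Omega_\e$ it
satisfies $\Div v\ge1_{N_j}-Cj^3a^2$ and $|v|\ls ja$, and in $C_k$ we have
$|\nabla v|\ls\min(1,(ja/r_k)^3)$. The viscous term is
$O(\|\nabla v\|_2)=O(j^{3/2}a)$. The force and the terms at $t=0,T$ are $O(ja)$.
Summing \eqref{kin} over dyadic radii bounds the convective term by
$C_ja^{2-3/\g}$, which is $o(a)$ because $\g>3$.
\end{proof}

\subsection{Equations in the homogeneous domain}

Define the matrix field $Z$ by
$Z(y)\xi=\frac12\operatorname{curl}(\vartheta(y)\,\xi\times y)$. Its columns are
divergence free, and $Z=\mathbb I$ on $B_2$. Solenoidal corrections of test
functions are used in \cite{A,Br}. Let $\vartheta_k$ and $Z_k$ denote
$\vartheta$ and $Z$ evaluated at $(x-x_k)/a$. Put
\[
p_\e=\Big(1-\sum_k\vartheta_k\Big)\vr_\e^\g,\qquad
\vF_\e\cdot\xi=-\sum_k\frac{1_{C_k}}a\int\bS(\nabla\vu_\e):\nabla(Z_k\xi)\,dx .
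\]
By the Cauchy--Schwarz inequality, $\vF_\e$ is bounded in
$L^2((0,T)\times\Omega)$.

\begin{Proposition}\label{prop-mom}
For $\varphi\in C_c^\infty([0,T)\times\Omega;\R^3)$, let
$\|\varphi\|_*=\|\varphi\|_{L^\infty W^{1,6}}+\|\d_t\varphi\|_{L^2L^2}$. The
weak formulation, including the initial term, of
\be\label{mom}
\d_t(\vr_\e\vu_\e)+\Div(\vr_\e\vu_\e\otimes\vu_\e)+\nabla p_\e+\vF_\e
=\Div\bS(\nabla\vu_\e)+\vr_\e\vf
\ee
holds up to an error $o(1)\|\varphi\|_*$, uniformly in $\varphi$.
\end{Proposition}

\begin{proof}
Let $\|\varphi\|_*=1$, and let $\varphi_k(t)$ be the mean of $\varphi$ over
$B(x_k,3a)$. The field $\varphi-\varphi^1-\varphi^2$, where
\[
\varphi^1=\sum_k\vartheta_k(\varphi-\varphi_k),\qquad\varphi^2=\sum_kZ_k\varphi_k,
\]
is a test function in $\Omega_\e$. Both corrections are bounded and supported
in $N_3$, and their time derivatives are bounded in $L^2L^2$. Their
contributions to the time derivative, initial and force terms therefore tend to
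zero.

Next, $\nabla\varphi^1$ is bounded in $L^\infty L^6$, so its viscous and
convective terms tend to zero. By \eqref{kin}, the convective term of
$\varphi^2$ is $O(a^{1-3/\g})$. Morrey's inequality gives
$|\varphi-\varphi_k|\ls a^{1/2}$ on $B(x_k,3a)$. Hence
\[
\Div(\varphi^1+\varphi^2)=\sum_k\vartheta_k\Div\varphi+O(a^{-1/2})1_{N_3}.
\]
By Lemma \ref{lem-p}, the pressure term is $\iint p_\e\Div\varphi+O(a^{1/2})$.
Finally $|C_k|=a$ and $|\varphi-\varphi_k|\ls\e^{1/2}$ on $C_k$. So the viscous
term of $\varphi^2$ produces $\iint\vF_\e\cdot\varphi$, up to $O(\e^{1/2})$.
\end{proof}

\subsection{Passing to the limit}

\subsubsection{Weak limits and strong convergence of the density}

This part follows Lions \cite{L} and Feireisl, Novotn\'y and Petzeltov\'a
\cite{FNP}. We check that the additional terms in \eqref{mom} are harmless.
Along a subsequence, $\vr_\e\to\vr$ in $C_w([0,T];L^\g)$,
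$\vu_\e\rightharpoonup\vu$, $\vF_\e\rightharpoonup\vF$ and
$\vr_\e\vu_\e\rightharpoonup\vr\vu$. The limit solves the renormalized
continuity equation in $(0,T)\times\R^3$.

For $\psi\in C_c^\infty(\Omega)$, the functions $t\mapsto\int\vr_\e\vu_\e\psi$
are uniformly bounded. By Proposition \ref{prop-mom}, they are the sum of a
sequence bounded in $W^{1,1}(0,T)$ and a sequence tending to zero in $L^2(0,T)$.
Thus $\vr_\e\vu_\e\to\vr\vu$ in $L^2W^{-1,2}$. It follows that
$\vr_\e\vu_\e\otimes\vu_\e\rightharpoonup\vr\vu\otimes\vu$ and
\be\label{ustrong}
\iint\vr_\e|\vu_\e-\vu|^2\to0 .
\ee

Now let $\psi\in C_c^\infty((0,T)\times\Omega)$, and test \eqref{mom} by
$\varphi_\e=\psi\nabla\Delta^{-1}b(\vr_\e)$. For $b=\sqrt\vr$ and its
truncations, $\|\varphi_\e\|_*\ls1$ by the renormalized equation. Hence
$p_\e\sqrt{\vr_\e}$ is bounded in $L^1_{loc}$, and
$p_\e\rightharpoonup\bar p$ in $L^{1+1/(2\g)}_{loc}$. So \eqref{NSB} holds with
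$\bar p$ in place of $\vr^\g$.

Next take $b=T_j$, the usual smooth truncation of $\vr$ at level $j$. Then
$\|\varphi_\e\|_*\le C_j$, and $\varphi_\e$ converges uniformly. The error in
Proposition \ref{prop-mom} therefore vanishes, and $\iint\vF_\e\cdot\varphi_\e$
converges to the corresponding term of the limit equation. The div--curl
argument of \cite{FNP} gives the effective viscous flux identity
\[
\overline{pT_j}-\bar p\,\overline{T_j}
=\nu\big(\overline{T_j\Div\vu}-\overline{T_j}\Div\vu\big),
\]
where bars denote weak limits. The left side is nonnegative by monotonicity,
since $p_\e$ is locally equi-integrable and equals $\vr_\e^\g$ outside $N_3$.
Letting $j\to\infty$ gives $\overline{\vr\Div\vu}\ge\vr\Div\vu$. The equations
for $\vr\log\vr$ and the strong convergence of the initial densities then give
$\int(\overline{\vr\log\vr}-\vr\log\vr)(\tau)\le0$ for a.e.\ $\tau$. Hence
$\vr_\e\to\vr$ in $L^1$, $\bar p=\vr^\g$, and \eqref{NSB} holds.

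By \eqref{ustrong}, $\vu_\e\to\vu$ in measure on $\{\vr>0\}$. The same is true
for the function $\bar\vu_\e$ obtained by averaging $\vu_\e$ over each $C_k$.

\subsubsection{Identification of the friction}

Choose $(t,x)$ uniformly at random in $(0,T)\times\Omega$. If $x\in C_k$, define
\[
U_\e(s,y)=\vu_\e(t+as,x_k+ay),\qquad
R_\e(s,y)=(a/\nu)^{1/\g}\vr_\e(t+as,x_k+ay),
\]
and $\xi_\e(s)=\bar\vu_\e(t+as,x)$. Set these functions to zero if
$t+as\notin(0,T)$ or if $x$ lies in no cube. Since $|C_k|=a$, the energy bound,
the Sobolev--Poincar\'e inequality on $C_k$, and Lemma \ref{lem-p} give
\be\label{blow}
\E\Big(|\xi_\e|^2+\|\nabla U_\e\|_{L^2(B_j)}^2+\|U_\e-\xi_\e\|^2_{L^6(B_j)}\Big)\le C,
\qquad\E\int_{B_j}R_\e^\g\le Cj^{3/2}
\ee
for each $j$ and small $\e$. The pair $(R_\e,U_\e)$ solves the renormalized
continuity equation. In $B_j\setminus\overline{B_1}$, while $t+as\in(0,T)$,
\be\label{resc}
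\d_s(\sigma_\e U_\e)+\Div(\sigma_\e U_\e\otimes U_\e)+\nu\nabla R_\e^\g
=\Div\bS(\nabla U_\e)+O(a\sigma_\e),
\ee
where $\sigma_\e=a\vr_\e(t+as,x_k+ay)$ satisfies
$\|\sigma_\e\|_{L^\infty L^\g}\ls a^{1-3/\g}\to0$.

Consider the joint law of $(t,x)$, $\xi_\e$, $U_\e$, the Young measure
$\delta_{R_\e}$, and the numbers $\int_{-j}^j\int_{B_j}R_\e^\g$,
$j\in\mathbb N$. By \eqref{blow}, these laws are tight for the local weak
topologies. Jakubowski's theorem \cite{J} states that, on a space whose points
are separated by countably many continuous functions, a tight sequence of laws
has a subsequence realized by almost surely convergent random variables. We use
such a realization and denote the limit by $(t,x),\xi,U,\av\cdot$. The law of
$(t,x)$ is fixed, so by Lusin's theorem its Borel functions pass to the limit.

A fixed shift of $s$ corresponds to a shift of $t$ by $O(a)$. Hence the limit is
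stationary in $s$, conditionally on $(t,x)$. Moreover
\be\label{xi}
\E[\xi\mid t,x]=\vu(t,x),\qquad\xi(s)=\vu(t,x)\ \text{for a.e.\ }s\ \text{if }\vr(t,x)>0 .
\ee
The second statement follows from the convergence in measure of $\bar\vu_\e$ on
$\{\vr>0\}$ and the continuity of translations.

\begin{Lemma}\label{lem-lim}
For a.e.\ $(t,x)$ with $\vr(t,x)>0$, the limit conditioned on $(t,x)$ is a local
flow with velocity $\vu(t,x)$ at infinity.
\end{Lemma}

\begin{proof}
Fix a sample. Locally, $U_\e$ is bounded in $L^2W^{1,2}$ and $R_\e$ in $L^\g$.
By the continuity equation, $R_\e$ is also locally bounded in $L^\infty L^1$.
Let $G_\e=R_\e^\g-\Div U_\e$, let $b\in C^1$ be eventually constant, and let
$\psi\in C_c^\infty(\R\times\{|y|>1\})$. Put $h_\e=\Delta^{-1}(\psi b(R_\e))$.
By the renormalized equation, $h_\e$ and $\nabla h_\e$ converge locally
uniformly. The field $\nabla(\psi h_\e)$ is bounded in $L^\infty W^{1,6}$, and
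its time derivative is bounded in $L^2L^2$. When we test \eqref{resc} by it,
all terms containing $\sigma_\e$ tend to zero. Therefore
\be\label{flux}
\iint\psi^2G_\e b(R_\e)
=-\iint G_\e\,(2\nabla\psi\cdot\nabla h_\e+h_\e\Delta\psi)+o(1).
\ee

First choose $1_{\vr>2n}\le b\le1_{\vr>n}$. Then
$|h_\e|+|\nabla h_\e|\le Cn^{-1/4}$, and \eqref{flux} gives
\[
\limsup_{\e\to0}\iint_{R_\e>2n}\psi^2R_\e^\g\le Cn^{-1/4}.
\]
So $R_\e^\g\rightharpoonup\bar q$ in $L^1_{loc}(\R\times\{|y|>1\})$, and
\eqref{resc} tends to the Lam\'e equation of Definition \ref{def-loc}. In
particular $G$ is harmonic in $y$.

For general $b$, the right side of \eqref{flux} now tends to
$\iint\psi^2G\av b$. Thus $B(R_\e)\Div U_\e\rightharpoonup\av{B(q-G)}$ for every
continuous, eventually constant $B$. These products are bounded in $L^2_{loc}$
and vanish in $B_1$, so the convergence holds on all of $\R\times\R^3$. The
fluxes $b(R_\e)U_\e$ and $R_\e U_\e$ converge by \cite[Lemma 5.1]{L}. This proves
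\eqref{ren}.

Finally, $\nabla U(s)\in L^2$ and the Lam\'e equation give a constant
$c(s)\ge0$ with $\|\bar q(s)-c(s)\|_{L^2(|y|>1)}\ls\|\nabla U(s)\|_2$. By
\eqref{blow}, $j^3\,\E c\ls j^{3/2}$ for all $j$, so $c=0$. The remaining
conditions follow from \eqref{blow} and \eqref{xi}.
\end{proof}

For all $(t,x)$, including the vacuum, write $U=W_{\xi(s)}+V$. Then $V\in L^6$
and $V=0$ on $\d B_1$, so $\cA(W_\xi,V)=0$. The field $\xi'-Z\xi'-W_{\xi'}$ has
the same two properties. By \eqref{drag},
\[
\cA(U,U)=\cK|\xi|^2+\cA(V,V),\qquad
-\cA(U,Z\xi')=\cK\,\xi\cdot\xi'-\cA(V,Z\xi').
\]
By definition, $\vF_\e(t+as,x)\cdot\xi'=-\cA(U_\e(s),Z\xi')$. Multiply by a
smooth function of $(t,x)$, take expectations, and let $\e\to0$. The integrands
are uniformly integrable by \eqref{blow}. With \eqref{xi} we obtain
\be\label{F}
(\vF-\cK\vu)(t,x)\cdot\xi'=-\E[\cA(V,Z\xi')\mid t,x].
\ee
On $\{\vr>0\}$, Lemma \ref{lem-lim} and Theorem \ref{thm-L} give
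$V=V[\bar q]=0$. This proves \eqref{law}.

\subsection{End of the proof}

Let $0\le\psi\in C([0,T])$, and split the dissipation into the parts outside and
inside $N_j$. For the first part use
$1_{\Omega\setminus N_j}\nabla\vu_\e\rightharpoonup\nabla\vu$. For the second use
the blow-up and Fatou's lemma, and then let $j\to\infty$. This gives
\[
\liminf_{\e\to0}\iint\psi\,\bS(\nabla\vu_\e):\nabla\vu_\e\ge
\iint\psi\Big(\bS(\nabla\vu):\nabla\vu+\E[\cA(U,U)\mid t,x]\Big).
\]
By Jensen's inequality, \eqref{xi} and \eqref{F}, the conditional expectation is
at least $\cK|\vu|^2+c|\vF-\cK\vu|^2$. The other terms in \eqref{en} converge or
are lower semicontinuous. This proves (i).

For (ii), let $P(\vr)=\vr^\g/(\g-1)$ and
\[
\mathcal E=\int_\Omega\Big(\frac12\vr|\vu-\mathbf U|^2+P(\vr)-P(r)-P'(r)(\vr-r)\Big)dx .
\]
Since $\g\ge2$ and $r$ is bounded below,
$\mathcal E\gtrsim\|\vr-r\|_2^2\gtrsim|\{\vr=0\}|$. We use the relative energy
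computation of \cite{FJN}: test the momentum equation by $\mathbf U$ and the
continuity equation by $\frac12|\mathbf U|^2-P'(r)$, and combine the results
with the energy inequality in (i). With $\mathbf w=\vu-\mathbf U$ this gives
\begin{multline*}
\mathcal E(\tau)+\int_0^\tau\!\!\int\Big(\bS(\nabla\mathbf w):\nabla\mathbf w
+\cK|\mathbf w|^2+c|\vF-\cK\vu|^2\Big)\\
\le C\int_0^\tau\mathcal E+\int_0^\tau\!\!\int
\Big(\frac{r-\vr}r\big(\Div\bS(\nabla\mathbf U)-\cK\mathbf U\big)\cdot\mathbf w
+(\vF-\cK\vu)\cdot\mathbf U\Big).
\end{multline*}
By \eqref{law}, the last integrand vanishes outside $\{\vr=0\}$. Young's
inequality therefore absorbs the last integral, up to
$C\int_0^\tau\mathcal E$. Gronwall's lemma gives $\mathcal E=0$. Every
subsequential limit thus equals $(r,\mathbf U)$, and (ii) follows.\qed

\end{document}
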